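\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}{\operatorname*{av}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill $\Box$\medskip}

\begin{document}

\title{Poisson statistics for $\beta$-expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<\beta<2$. We study the $2^N$ sums $\sum_{i=1}^N a_i\beta^{-i}$ with
digits $a_i\in\{0,1\}$ on the scale $2^{-N}$ of their mean spacing. For almost
every $\beta$ in the interval of transversality $(1.495\ldots,2)$, we prove
that they converge locally to a Poisson process whose intensity is the density
of the Bernoulli convolution. The normalized gaps are asymptotically
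independent and exponentially distributed, and the pair correlation is
Poissonian. This settles a conjecture of Benjamini and Solomyak on that
interval. It also gives the limit law of the small remainders produced by the
random $\beta$-transformation. In the last section we deduce, on the same
interval, the Khintchine theorem for $\beta$-expansions conjectured by Baker.
\end{abstract}

\maketitle

\section{Introduction}

Let $1<\beta<2$ and $J_\beta=[0,1/(\beta-1)]$. Each $x\in J_\beta$ has at least
one {\it $\beta$-expansion} $x=\sum_{i\ge1}a_i\beta^{-i}$ with $a_i\in\{0,1\}$.
The random $\beta$-transformation $K_\beta$ of [DK] acts on pairs $(\omega,x)$,
where $\omega$ is a sequence of coin tosses, and uses the next toss whenever
both digits are possible. It generates all expansions of $x$ [DdV1]. If its
first $N$ digits form the word $a$, the second coordinate after $N$ steps is
the {\it remainder}
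\begin{equation}\label{remainder}
\pi_2\big(K_\beta^N(\omega,x)\big)=\beta^N\big(x-x(a)\big),
\qquad\mbox{where}\quad x(a)=\sum_{i=1}^N\frac{a_i}{\beta^i}.
\end{equation}
Dajani and de Vries [DdV2] constructed absolutely continuous invariant measures
for $K_\beta$, and deduced that almost every $x$ has a continuum of expansions
containing every finite block. In particular, the remainders of a typical $x$
become arbitrarily small. To say how small they are at time $N$, one has to
know how the $2^N$ numbers $x(a)$ lie in $J_\beta$. We list them as
$$x_1\le x_2\le\cdots\le x_{2^N}.$$

On the macroscopic scale these points are distributed according to the {\it
Bernoulli convolution} $\delta_\beta$, the law of $\sum a_i\beta^{-i}$ for
independent fair digits. This is also the second marginal of the measure of
maximal entropy of $K_\beta$ [DdV1]. Much is known about $\delta_\beta$; see
[H], [Sh], [V], [KK], and see [Ke] for its relation to the number of
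expansions. We shall use two results. The first is due to Solomyak [So], and
the second to Shmerkin and Solomyak [SS].

\begin{Theorem}\label{solomyak}
For almost every $\beta\in(1,2)$, the measure $\delta_\beta$ has a density
$\rho\in L^2(\R)$.
\end{Theorem}

\begin{Theorem}\label{double}
Let $\lambda_*$ be the smallest number in $(0,1)$ that is a multiple zero of a
nonzero power series with coefficients in $\{-1,0,1\}$. Then
$\lambda_*=0.66847\ldots$.
\end{Theorem}

Put $\beta_*=1/\lambda_*=1.495\ldots$. The interval $(\beta_*,2)$ is known as
the {\it interval of transversality}.

The measure $\delta_\beta$ describes the points $x_i$ down to the scale
$\beta^{-N}$. Their mean spacing, of order $2^{-N}$, is exponentially smaller.
On the basis of numerical experiments, Benjamini and Solomyak [BS] conjectured
that for almost every $\beta\in(1,2)$ the spacings are those of a Poisson
process. They proved upper and lower bounds for the pair correlation, averaged
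over parameters in the interval of transversality. The purpose of this paper is
to prove their conjecture on that interval. We show that for almost every
$\beta\in(\beta_*,2)$ and every $t\ge0$,
$$
\lim_{N\to\infty}2^{-N}\,\#\big\{i:\ 2^N\delta_\beta([x_i,x_{i+1}])>t\big\}
=e^{-t}.
$$
More generally, the whole local point process converges to a Poisson process
(Theorems \ref{main} and \ref{gaps}). The range $1<\beta<\beta_*$ remains open.

Poisson laws are known for lacunary sequences and geometric progressions modulo
one [RZ], [ABTY], and for the subset sums of $N$ independent random weights
[BCMN]. They are proved by computing the correlations of all orders. Here, a
cluster of $m$ points imposes $m-1$ polynomial conditions on the single
parameter $\beta$, and integration over $\beta$ accounts for only one of them.
We therefore integrate over $\beta$ only in Section 2, where we obtain a Fourier
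estimate and a statement about pairs of words. After that $\beta$ is fixed, and
we exploit the fact that a translation by $\beta^{-j}$ preserves half of the
points. In Section 3 we show that a function which is almost invariant under
most of these translations is almost locally constant. In Section 4 we show
that the digits of any number of neighbouring points, read at a random place,
are asymptotically independent. These facts are combined in Section 5.
Section 6 contains open problems and two applications: the limit law of the
small remainders (\ref{remainder}), and Baker's conjecture [B1] for
$\beta\in(\beta_*,2)$.

\section{Properties of typical bases}

Write $\lambda=1/\beta$, and denote Lebesgue measure by $|\cdot|$. The elements
of $W=\{0,1\}^N$ are called {\it words}, and $d$ is the Hamming distance. For
$p\in\Z^N$ put
$$\ell(p)=2^N\sum_{j=1}^Np_j\lambda^j .$$
The standard basis of $\Z^N$ is $e_1,\ldots,e_N$.

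Fix $\lambda_2\in(1/2,\lambda_*)$. By Theorem \ref{double} and compactness,
there is a $\tau>0$ such that every power series $G$ with coefficients in
$\{-1,0,1\}$ and $G(0)\ne0$ satisfies
\begin{equation}\label{trans}
\max\{|G(\lambda)|,|G'(\lambda)|\}\ge\tau,\qquad 1/2\le\lambda\le\lambda_2 .
\end{equation}
Choose $r\ge1$ with $\sum_{i\ge r}i\lambda_2^{i-1}<\tau/2$. Let
$I=[\lambda_0,\lambda_1]\subset(1/2,\lambda_2)$ be an interval containing no
root of a nonzero polynomial of degree at most $2r$ with integer coefficients
in $[-2,2]$. All these polynomials then have modulus at least some $\gamma_0>0$
on $I$. Countably many such intervals cover almost all of $(1/2,\lambda_*)$, so
it is enough to consider $\lambda\in I$. Constants in this section may depend
on $I$. Put $\kappa=\frac12\log(2\lambda_0)$, and note that
$\lambda_1<e^{-\kappa}<1$.

Let $\mathcal P$ be the set of polynomials $P$ with integer coefficients in
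$[-4,4]$ and $P(0)\ne0$. There are $C,\alpha>0$ such that for $P\in\mathcal P$,
$0<y\le1/2$ and $s>0$,
\begin{equation}\label{sublevel}
\begin{aligned}
&|\{\lambda\in I:|P(\lambda)|\le y\}|\le Cy^\alpha,\\
&|\{\lambda\in I:|P(\lambda)|\le y,\ |P'(\lambda)|>s\}|\le Cy/s .
\end{aligned}
\end{equation}
Indeed, by Jensen's formula, $P$ takes each value in $[-1/2,1/2]$ a bounded
number of times in the disc $|z|\le0.8$. The second bound follows by a change
of variables. If $z_1,z_2,\ldots$ are the zeros of $P$ in this disc, then
division by a Blaschke product and Harnack's inequality give
$|P(\lambda)|\ge c\prod|\lambda-z_i|$ on $I$. This gives the first bound.

\begin{Lemma}\label{sparse}
There is an $\eta>0$ such that for almost every $\lambda\in I$ and all large
$n$, every $P\in\mathcal P$ of degree less than $n$ with at most $\eta n$
nonzero coefficients satisfies $|P(\lambda)|>e^{-\kappa n}$.
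\end{Lemma}

\pf For small $\eta$ there are at most $e^{\alpha\kappa n/2}$ such polynomials.
Apply (\ref{sublevel}) and the Borel--Cantelli Lemma.
\epf

The next lemma is proved by the method of Erd\H{o}s [E] and Kahane [Ka]. We need
it for frequencies beyond $\beta^N$, and there we use that $2\lambda_1^2<1$.

\begin{Lemma}\label{EK}
There is a $c_0\in(0,1)$ such that for almost every $\lambda\in I$ and all
large $N$,
$$
\frac1N\sum_{j=1}^N\sin^2(\pi z\lambda^j)\ge c_0
\qquad\mbox{whenever}\quad\lambda^{-N/5}\le z\le N2^N .
$$
\end{Lemma}

\pf Given $\lambda$ and $z$, let $n\le N$ be maximal with $z\lambda^n\ge1$. Then
$n\ge\lfloor N/5\rfloor$. For $0\le i<n$ write
$z\lambda^{n-i}=k_i+\varepsilon_i$, with $k_i\in\N$ and
$|\varepsilon_i|\le1/2$. Either $k_0\le2$, or $n=N$ and
$k_0\le2N(2\lambda_1)^N$. Moreover $k_1\le4k_0$, and
$$
\big|k_{i+2}-k_{i+1}^2/k_i\big|\le
C\max\{|\varepsilon_i|,|\varepsilon_{i+1}|,|\varepsilon_{i+2}|\}
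$$
with an absolute constant $C$. So $k_i$ and $k_{i+1}$ leave a bounded number of
choices for $k_{i+2}$, and they determine it if the three errors are less than
$1/(2C)$.

Suppose that at most $\delta N$ of the errors are at least $1/(2C)$ in modulus.
Given $n,k_0,k_1$, there are then at most $e^{\delta'N}$ possible sequences
$(k_i)$, where $\delta'\to0$ as $\delta\to0$. Each of them confines $\lambda$
to an interval of length $O(\lambda_1^n/k_0)$ around $k_{n-2}/k_{n-1}$. Summing
over $k_1$, $k_0$ and $n$, we see that the $\lambda$ for which such a $z$ exists
have measure
$$O\Big(Ne^{\delta'N}\big(\lambda_1^{N/5}+(2\lambda_1^2)^N\big)\Big).$$
For small $\delta$ this is summable in $N$, and the lemma follows.
\epf

We shall also meet polynomials with a few coefficients outside $\{-1,0,1\}$.
They need not satisfy (\ref{trans}), and the following lemma deals with their
double zeros. In it, a sequence $(f_0,\ldots,f_{n-1})$ is identified with the
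polynomial $\sum f_ix^i$.

\begin{Lemma}\label{tangent}
For every $\eta>0$ there is a $c>0$ such that the following holds for all large
$m$, all $n\ge m$ and all $\lambda\in I$. Let
$E\subset\{0,1\}^n\times\{0,1\}^n$, and suppose that each of $(f-g)(\lambda)$
and $(f-g)'(\lambda)$ varies by at most $4^{-m}$ as $(f,g)$ ranges over $E$.
Then at most $e^{-cm}2^n$ sequences $f$ occur in a pair $(f,g)\in E$ such that
$f$ and $g$ differ in at least $\eta m$ of the first $m$ places.
\end{Lemma}

\pf Let $(f,g),(\tilde f,\tilde g)\in E$ and $j\le m-r$. We first show:
\begin{itemize}
\item[($*$)] if $f,\tilde f$ agree in the first $j+r$ places, then
$g,\tilde g$ agree in the first $j$ places.
\end{itemize}
Otherwise, let $i<j$ be the first index with $g_i\ne\tilde g_i$. At $\lambda$,
the value and the derivative of $x^{-i}(g-\tilde g)$ differ from those of
$x^{-i}(f-\tilde f)$ by $O(m2^{-m})$. The latter are less than $\tau/2$ in
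modulus by the choice of $r$, and this contradicts (\ref{trans}). By symmetry,
($*$) also holds with the two components interchanged.

Choose $R$ with $8\lambda_1^R<\gamma_0/2$, and put $L=r+R$. Let $(f,g)\in E$ and
$0\le j\le m-L$. Call $j$ {\it full} for $f$ if each of the $2^L$ extensions of
$(f_0,\ldots,f_{j-1})$ by $L$ digits begins the first component of some pair in
$E$. Define fullness for $g$ in the same way, using second components.

Suppose that $j$ is full for both $f$ and $g$. Let $E_j$ be the set of pairs in
$E$ that agree with $(f,g)$ in the first $j$ places. Choose $(f^*,g^*)\in E_j$
with $f^*(\lambda)$ maximal. Then $g^*(\lambda)$ is within $4^{-m}$ of its
maximum on $E_j$. By fullness, some pair in $E$ has a first component that
begins with the first $j+r$ digits of $f^*$, followed by $R$ ones. By ($*$) this
pair lies in $E_j$. The same is true for $g^*$. Hence both
$\sum_{i\ge j+r}f_i^*\lambda^i$ and $\sum_{i\ge j+r}g_i^*\lambda^i$ lie between
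$$
\frac{\lambda^{j+r}(1-\lambda^R)}{1-\lambda}-4^{-m}
\quad\mbox{and}\quad\frac{\lambda^{j+r}}{1-\lambda}.
$$
Let $q_j$ be the truncation of $f^*-g^*$ to degrees less than $j+r$. It agrees
with $f-g$ in degrees less than $j$, and
$$|(f-g)(\lambda)-q_j(\lambda)|\le\lambda^j(4\lambda^R+2^{1-m}).$$
Suppose that $j+r+1$ is also full for both $f$ and $g$. The polynomial
$x^{-j}(q_{j+r+1}-q_j)$ has degree at most $2r$ and integer coefficients in
$[-2,2]$, and its modulus at $\lambda$ is less than $\gamma_0$. So it is zero.
Its coefficient of $x^r$ is $f_{j+r}-g_{j+r}$, and therefore $f_{j+r}=g_{j+r}$.

Consequently, if $f$ and $g$ differ in $\eta m$ of the first $m$ places, then
for one of them at least $\eta m/5$ indices are not full. At least
$\eta m/(5L)$ of these lie in one residue class modulo $L$. Reveal a random
element of $\{0,1\}^m$ in blocks of length $L$ starting at the indices of this
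class. At each index that is not full, it ceases to be a possible prefix with
probability at least $2^{-L}$. So, for either component, at most
$$2^mL(1-2^{-L})^{\eta m/(5L)}$$
prefixes of length $m$ have that many indices which are not full. By ($*$), the
first $m$ digits of $g$ determine the first $m-r$ digits of $f$. The assertion
follows.
\epf

Call a word $f\in W$ {\it $(\varepsilon,\delta)$-good} if there are no $g\in W$
and nonzero $V\in\{-4,\ldots,4\}^N$ such that
\begin{equation}\label{bad}
d(f,g)\le(\tfrac12-\varepsilon)N,\qquad
\#\{j:V_j\ne2(f_j-g_j)\}\le\delta N,\qquad |\ell(V)|\le N .
\end{equation}
Thus a good word differs from each of its neighbours in about half of the
places or more, and this remains true under sparse perturbations.

\begin{Proposition}\label{good}
For every $\varepsilon\in(0,1/2)$ there is a $\delta>0$ such that for almost
every $\lambda\in I$, as $N\to\infty$,
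\begin{itemize}
\item[(i)] all but $o(2^N)$ words are $(\varepsilon,\delta)$-good,
\item[(ii)] there are $o(2^N)$ pairs of words with
$0<d(f,g)\le(\frac12-\varepsilon)N$ and $|\ell(f-g)|\le N$.
\end{itemize}
\end{Proposition}

\pf A Hamming ball of radius $(\frac12-\varepsilon)N$ has at most $2^{(1-h)N}$
elements, for some $h=h(\varepsilon)\in(0,1)$. Take $\eta$ from Lemma
\ref{sparse}, choose $\theta\in(0,\eta)$ with $4^\theta<e^{h\kappa}$, and put
$m=\lfloor\theta N\rfloor$.

For a solution $(f,g,V)$ of (\ref{bad}), put $v=V-2(f-g)$ and write
$\sum V_jx^j=x^tP(x)$ with $P\in\mathcal P$ and $1\le t\le N$. There are at most
$e^{\delta'N}$ possible vectors $v$, where $\delta'\to0$ as $\delta\to0$. For
large $N$,
$$|P(\lambda)|\le N2^{-N}\lambda_0^{-t}\le e^{-\kappa N}\le4^{-m}.$$
We distinguish two cases.

Suppose that $|P'(\lambda)|>4^{-m}$. Given $f,v,t$, the digits $g_j$ with $j<t$
are determined, so there are at most $2^{N+1}\min\{2^{-t},2^{-hN}\}$ choices
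for $g$. Also
$$\min\{2^{-t},2^{-hN}\}\lambda_0^{-t}\le(2\lambda_0)^{-hN}=e^{-2h\kappa N}.$$
By (\ref{sublevel}), the number of solutions of this kind, integrated over
$\lambda\in I$, is $O(2^NN^2e^{(\delta'-h\kappa)N})$. So for small $\delta$ and
almost every $\lambda$, there are $o(2^N)$ of them. By (\ref{trans}), every
solution with $v=0$ is of this kind when $N$ is large. This proves (ii).

Suppose that $|P'(\lambda)|\le4^{-m}$, and that $\lambda$ is as in Lemma
\ref{sparse}. Then $P$ has more than $\eta N$ nonzero coefficients, so
$N-t+1\ge m$. The truncation of $P$ to degrees less than $m$ is $O(\lambda^m)$
at $\lambda$, so it has more than $\eta m$ nonzero coefficients. If
$\delta<\eta\theta/4$, then $f$ and $g$ differ in at least $\eta m/2$ of the
places $t,\ldots,t+m-1$. For fixed $v$ and $t$, Lemma \ref{tangent} applies to
the parts of $f$ and $g$ from place $t$ on. It leaves at most $e^{-cm}2^N$ words
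$f$, where $c$ does not depend on $\delta$. For small $\delta$ the sum over $v$
and $t$ is $o(2^N)$, and (i) follows.
\epf

In Sections 3--5 we fix a $\lambda$ for which the conclusions of Theorem
\ref{solomyak}, Lemma \ref{EK} and Proposition \ref{good} (for all rational
$\varepsilon$) hold. Constants may depend on $\lambda$, and $o(\cdot)$ refers
to $N\to\infty$.

\section{The translations $U_j$ and the counting function}

For functions on $\R$ we use the normalizations
$$
\langle F\rangle=2^{-N}\int_\R F(y)\,dy,\qquad
\|F\|_q=\langle|F|^q\rangle^{1/q},
$$
and $\av$ denotes the average over a finite index set. Put
$$
U_jF(y)=F(y-\ell(e_j)),\qquad
A=\av_{1\le j\le N}\tfrac14(2+U_j+U_j^{-1}).
$$
Let $S_LF(y)$ be the mean of $F$ over $[y-L/2,y+L/2]$. We write $S=S_\Lambda$,
where $\Lambda=2^N\lambda^{N/5}/N$. The operators $A$ and $S$ commute, preserve
positivity, and are contractions in every $L^q$.

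\begin{Lemma}\label{gap}
Let $F$ be Lipschitz with compact support, and let $n\in\N$. Put
$\Delta=N^{-2}(\|F\|_2^2+\|F'\|_2^2)$. Then
\begin{itemize}
\item[(i)] $\|F-SF\|_2^2\le c_0^{-1}\av_j\|F-U_jF\|_2^2+O(\Delta)$,
\item[(ii)] $\|A^n(F-SF)\|_2^2\le4(1-c_0)^{2n}\|F\|_2^2+O(\Delta)$.
\end{itemize}
\end{Lemma}

\pf Use Plancherel's Theorem. The multiplier of $1-S$ is at most
$\min\{2,\pi\Lambda|\xi|\}$ in modulus, so the frequencies with
$|\xi|<1/(N\Lambda)$ or $|\xi|>N$ contribute $O(\Delta)$. At all other
frequencies $\av_j\sin^2(\pi\xi\ell(e_j))\ge c_0$, by Lemma \ref{EK}. The
multiplier of $1-U_j$ has modulus $2|\sin(\pi\xi\ell(e_j))|$, and that of $A$ is
$\av_j\cos^2(\pi\xi\ell(e_j))$.
\epf

For a bounded measurable $\varphi\ge0$ with compact support, write
$$
\bar\varphi=\int\varphi,\qquad\varphi_p(y)=\varphi(\ell(p)-y),\qquad
Z_\varphi=\sum_{f\in W}\varphi_f .
$$
Put $\rho_N(y)=\rho(2^{-N}y)$. If $(2\lambda)^N=o(L)$ and $L=o(2^N)$, then
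\begin{equation}\label{macro}
\|S_LZ_\varphi-\bar\varphi\rho_N\|_2\to0 .
\end{equation}
Indeed, let $h=2^{-N}L$. The digits after the $N$-th move a point by
$O(\lambda^N)=o(h)$. So $S_LZ_\varphi(2^Nx)$ lies between two functions of the
form $\bar\varphi h^{-1}\delta_\beta([x-h'/2,x+h'/2])$ with $h'/h\to1$, and both
tend to $\bar\varphi\rho$ in $L^2(\R)$.

\begin{Lemma}\label{UI}
We have $\|Z_\varphi\|_2=O(1)$ and
$\lim_{M\to\infty}\limsup_{N\to\infty}\|(Z_\varphi-M)_+\|_2=0$.
\end{Lemma}

\pf Every $\varphi$ is dominated by a finite sum of translates of $(1-|t|)_+$,
so we may take $\varphi$ to be this function. Write $Z=Z_\varphi$. Then
$\|Z\|_1=1$ and $\|Z'\|_2\le3\|Z\|_2$. Put $Z_j=\sum_f(-1)^{f_j}\varphi_f$.
Since $U_j\varphi_p=\varphi_{p+e_j}$, we have
\begin{equation}\label{identity}
Z-U_jZ=Z_j+U_jZ_j .
\end{equation}
For each $\varepsilon>0$,
\begin{equation}\label{signed}
\av_jZ_j^2=\sum_{f,g}\Big(1-\frac{2d(f,g)}N\Big)\varphi_f\varphi_g
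\le Z+2\varepsilon Z^2+Y_\varepsilon,
\end{equation}
where $Y_\varepsilon\ge0$ and $\|Y_\varepsilon\|_1\to0$ by Proposition
\ref{good}(ii). Lemma \ref{gap}(i) and (\ref{macro}) now give
$$
\|Z\|_2^2\le2\|SZ\|_2^2+2\|Z-SZ\|_2^2
\le O(1)+\big(16\varepsilon/c_0+o(1)\big)\|Z\|_2^2 .
$$
Taking $\varepsilon$ small, we get $\|Z\|_2=O(1)$.

Next let $F=(Z-M)_+$. We have $|F-U_jF|\le|Z-U_jZ|$, and the left side vanishes
outside a set of measure $2^{N+1}/M$. By (\ref{identity}), $\|F-U_jF\|_2^2$ is
at most $4\langle Z_j^21_{T_j}\rangle$ for some set $T_j$ of that measure. Where
$Z\le M^{1/4}$ we use $Z_j^2\le M^{1/2}$, and where $Z>M^{1/4}$ we use
(\ref{signed}). As $\varepsilon$ is arbitrary, this gives
$\av_j\|F-U_jF\|_2^2=O(M^{-1/4})+o(1)$. By Lemma \ref{gap}(i), the same bound
holds for $\|F-SF\|_2^2$. Finally, $0\le SF\le SZ$ and $\|SF\|_1=O(1/M)$. In
view of (\ref{macro}), $\limsup_N\|SF\|_2$ tends to $0$ as $M\to\infty$.
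\epf

\section{The digits of neighbouring points}

We need a set slightly larger than $W$. For $B\subset\{1,\ldots,N\}$ with
$\#B=k$, let
$$
W^B=\{p\in\Z^N:\ p_j\in\{-1,0,1\}\mbox{ for }j\in B,\quad
p_j\in\{0,1\}\mbox{ for }j\notin B\}.
$$
In this section $k$ and $K>0$ are fixed, and all estimates are uniform in $B$.
The set $W^B$ is a union of $2^k$ translates of $W$. By Lemma \ref{UI} and the
Cauchy--Schwarz inequality, it contains $O(2^N)$ pairs $p,q$ with
$|\ell(p-q)|\le2K$. Call $p$ {\it $M$-crowded} if it has more than $M$ such
partners $q$, itself included. There are $O(2^N/M)$ points that are
$M$-crowded.

A {\it cluster} is a tuple $(p^1,\ldots,p^m)$ of distinct points of $W^B$ with
$|\ell(p^i-p^{i'})|\le K$ for all $i,i'$. Its {\it bias} is
$$b=\av_{j\notin B}\,(-1)^{p_j^1+\cdots+p_j^m}.$$
For $T\subset\{1,\ldots,m\}$, let $b_T$ be the bias of $(p^i)_{i\in T}$, with
$b_\varnothing=1$. The proportion of places $j\notin B$ at which
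$(p^1_j,\ldots,p^m_j)$ equals a given $a\in\{0,1\}^m$ is
\begin{equation}\label{freq}
2^{-m}\sum_T(-1)^{\sum_{i\in T}a_i}\,b_T .
\end{equation}

\begin{Proposition}\label{bias}
For all $m\ge1$ and $\gamma>0$, only $o(2^N)$ points of $W^B$ belong to a
cluster of size $m$ with $|b|>\gamma$.
\end{Proposition}

\pf We use induction on $m$. The case $m=1$ is the law of large numbers, so let
$m\ge2$. We may assume that $\gamma\le1/10$ is rational. Put
$\varepsilon=\gamma^2/16$, and take $\delta\le1/100$ as in Proposition
\ref{good}. For $p\in W^B$, let $\hat p\in W$ be obtained by replacing the
digits in $B$ with zeros. Call $p$ good if $\hat p$ is
$(\varepsilon,\delta)$-good. Let $z(p)$ be the unit vector
$(N-k)^{-1/2}((-1)^{p_j})_{j\notin B}$.

Fix $M_0$. Call a cluster $(p^1,\ldots,p^m)$ with $|b|>\gamma$ a {\it source} if
$p^1$ is not $M_0$-crowded, all $p^i$ are good, and $|b_T|\le2^{-m}\delta/4$ for
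every nonempty proper subset $T$. By Proposition \ref{good} and the induction
hypothesis, only $o(2^N)$ points fail to be good or belong to a smaller cluster
with bias exceeding $2^{-m}\delta/4$ in modulus. Each of them shares a cluster
with at most $M_0$ points that are not $M_0$-crowded. Since $M_0$ is arbitrary,
it suffices to show that there are $o(2^N)$ sources.

We divide the sources into two types, and attach to each a set of {\it movable}
places $j\notin B$.
\begin{itemize}
\item[{\bf I.}] If $b\le1-\delta/2$, then $j$ is movable when the digits at $j$
are $(0,\ldots,0,1)$. The {\it image} of the source under $j$ is
$(p^1+e_j,\ldots,p^{m-1}+e_j)$.
\item[{\bf II.}] If $b>1-\delta/2$, then $j$ is movable when the digits at $j$
are $(0,\ldots,0,1,1)$. The image is $(p^1+e_j,\ldots,p^{m-2}+e_j)$.
\end{itemize}
Type II does not occur for $m=2$, since $V=2(p^1-p^2)$ would contradict the
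goodness of $p^1$. Every image is a cluster. By (\ref{freq}), every source has
at least $2^{-m}\delta(N-k)/4$ movable places.

We claim that, for large $N$, a given image arises from at most
$16M_0/\gamma^2$ pairs (source, $j$) of a given type. The vector $p^m+e_j$ has
exactly one digit $2$, so it determines $j$ and $p^m$. Together with the image,
it determines the source up to at most $M_0$ choices. So we have to show that
at most $16/\gamma^2$ vectors $p^m+e_j$ occur.

Let $p^m+e_j$ and $q^m+e_{j'}$ be two different ones. The vector
$V=2(p^m+e_j-q^m-e_{j'})$ is nonzero, has entries in $[-4,4]$, and satisfies
$|\ell(V)|\le4K$. It equals $2(\hat p^m-\hat q^m)$ outside $k+2$ places. As
$p^m$ is good, $d(\hat p^m,\hat q^m)>(\frac12-\varepsilon)N$. Hence
\begin{equation}\label{orth}
z(p^m)\cdot z(q^m)\le\gamma^2/8 .
\end{equation}
On the other hand, there is a vector $z$ of norm at most $1$ such that
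\begin{equation}\label{corr}
|z(q^m)\cdot z|\ge\gamma/2
\end{equation}
for every source $(q^1,\ldots,q^m)$ with the given image and type. To see this,
let $D$ be the set of places outside $B$ at which the digits of the image have
an odd sum.

For type I, let $z$ have the entry $-(N-k)^{-1/2}$ on $D$ and $(N-k)^{-1/2}$
elsewhere. Then $z(q^m)\cdot z$ is the bias of the source, up to $O(1/N)$.

For type II, fix one source $(p^1,\ldots,p^m)$ with the given image. Let $z$
agree with $z(p^m)$ on $D$ and vanish elsewhere. The digit sum of a source of
type II is odd in fewer than $\delta N/4$ places outside $B$. So, with at most
$\delta N/4+k+1$ exceptions, the $i$-th entry of $p^m-p^{m-1}$ is $2p^m_i-1$
for $i\in D$ and $0$ for $i\notin D$. The same holds for $q$. Let $g$ be the
word that agrees with $q^m$ on $D$ and with $\hat p^m$ elsewhere. Then
$$V=(p^m-p^{m-1})-(q^m-q^{m-1})$$
has entries in $[-4,4]$, satisfies $|\ell(V)|\le2K$, and equals $2(\hat p^m-g)$
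outside $\delta N$ places. If $V=0$, then $d(\hat p^m,g)\le\delta N$. Otherwise
$d(\hat p^m,g)>(\frac12-\varepsilon)N$, because $p^m$ is good. By the condition
on the $b_T$, the ratio $\#D/(N-k)$ is within $\delta$ of $1/2$. In both cases
$$|z(q^m)\cdot z|=\frac{|\#D-2d(\hat p^m,g)|}{N-k}\ge\frac13,$$
and (\ref{corr}) is proved.

We now argue as in the Johnson bound of coding theory. Take $n$ different
vectors $q^m+e_j$ for which the inner products in (\ref{corr}) have the same
sign, and add the corresponding $z(q^m)$. Estimating the squared norm of the
sum by (\ref{corr}) and (\ref{orth}), we get
$n^2\gamma^2/4\le n+n^2\gamma^2/8$. Thus $n\le8/\gamma^2$, which proves the
claim.

Finally, put $M=N^{1/m}$ and count the pairs (source, $j$). There are
$O(2^NM^{m-2})$ images whose first point is not $M$-crowded. By the claim they
account for $o(N2^N)$ pairs. For each $j$, there are $O(2^N/M)$ points $p^1$
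such that $p^1+e_j$ is $M$-crowded, and each begins at most $M_0^{m-1}$ sources.
This again gives $o(N2^N)$ pairs. Since every source has a positive proportion
of movable places, there are $o(2^N)$ sources.
\epf

For $y\in\R$, consider the points $p\in W^B$ with $|\ell(p)-y|\le K/2$, and read
their digits at a uniformly random place $j\notin B$. Let $\zeta(y)$ be the
total variation distance between the law of these digits and that of
independent fair digits. If there are no such points, put $\zeta(y)=0$. Then
\begin{equation}\label{iid}
\|\zeta\|_1\to0 .
\end{equation}
Indeed, the $y$ with more than $M$ such points have measure $O(2^N/M)$. By
Proposition \ref{bias} and (\ref{freq}), the remaining $y$ satisfy
$\zeta(y)\le2^M\gamma$ outside a set of measure $o(2^N)$, for every $\gamma>0$.

\section{Main Theorem}

Fix a Lipschitz function $\varphi:\R\to[0,1/2]$ supported in $[-K/2,K/2]$, and
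let $s\in[0,1]$. Put
$$Z=Z_\varphi,\qquad\Phi_s=\prod_{f\in W}(1-s\varphi_f).$$
As in the Stein--Chen method [C], we shall show that the other points look the
same from a word as from a random location. To do so, we average $\Phi_s$ over
the $2^k$ locations obtained by changing $k$ digits of the word. Conditioning
on the presence of the word then costs a factor of about $2^k$. The point is
that the average can be controlled outside a set of density about $4^{-k}$.

Let $k$ be large. In this section the constants in $O(\cdot)$ do not depend on
$k$, while $o(1)$ refers to $N\to\infty$ with $k$ fixed. For each large $N$ we
choose a set $B$ of $k$ places in $(N/4,N]$ with the following property:
\begin{itemize}
\item[($**$)] at most $(O(1/k)+o(1))2^N$ pairs of distinct words with
$|\ell(f-g)|\le K$ differ in fewer than $k/8$ places of $B$.
\end{itemize}
This holds on average for a random $B$. Indeed, there are $O(2^N)$ pairs of
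distinct words with $|\ell(f-g)|\le K$, and all but $o(2^N)$ of them have
$d(f,g)>7N/16$. Such a pair differs in a proportion at least $1/4-o(1)$ of the
places in $(N/4,N]$, and Chebyshev's inequality applies.

Below, $u$ runs through the $2^k$ words supported on $B$. Note that
$\ell(u)=o(\Lambda)$ and
$$
\Phi_s(y+\ell(u))=\prod_{p\in W^B:\ p+u\in W}\big(1-s\varphi_p(y)\big).
$$
If $p\in W^B$ has $i$ nonzero digits in $B$, then the proportion of $u$ with
$p+u\in W$ is $\mu_p=2^{-i}$. Call $p$ {\it light} if $i\ge k/8$, and {\it
heavy} otherwise. Define
$$
G=1-\av_u\prod_{\substack{p\ {\rm light}\\ p+u\in W}}(1-s\varphi_p),\qquad
H=\sum_{p\ {\rm light}}\mu_p\varphi_p,\qquad
\Gamma=\Big(G-\frac Hk\Big)_+ .
$$
We have $0\le\Gamma\le G\le1$ and $G\le H\le\av_uZ(\cdot+\ell(u))$. In the same
way, $|G'|$ and $|H'|$ are at most $\av_uZ_{|\varphi'|}(\cdot+\ell(u))$. By Lemma
\ref{UI}, $\|\Gamma\|_2$ and $\|\Gamma'\|_2$ are $O(1)$.

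\begin{Lemma}\label{constant}
We have $|\Gamma-S\Gamma|\le O(1/k)+R$, where $\|R\|_2=O(2^{-k})+o(1)$.
\end{Lemma}

\pf For $j\notin B$ and $a\in\{0,1\}$, define $\Gamma^{j,a}$ like $\Gamma$, but
with $\varphi_p$ replaced by $2\varphi_p$ if $p_j=a$ and by $0$ otherwise. These
functions take values in $[0,1]$. The map $p\mapsto p+e_j$ does not change the
digits in $B$, so
\begin{equation}\label{shift}
\Gamma^{j,1}=U_j\Gamma^{j,0}.
\end{equation}

Fix $y$ with $H(y)>0$. Let $Q=G-H/k$, and let $\tilde Q$ be obtained from $Q$ by
replacing each $\varphi_p$ with $2\xi_p\varphi_p$, where the $\xi_p$ are
independent fair digits. Since $Q$ is affine in each $\varphi_p$, the mean of
$\tilde Q$ is $Q$. Changing $\xi_p$ changes $\tilde Q$ by at most
$c_p=4\mu_p\varphi_p$, and the sum of $c_p^2$ over the light points is at most
$16\cdot2^{-k/8}H$. The bounded differences inequality [M] gives
$$
{\rm Prob}\big(|\tilde Q-Q|\ge t\big)\le2\exp\Big(-\frac{2t^2}{\sum c_p^2}\Big)
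\le2\exp\Big(-\frac{2^{k/8}t^2}{8H}\Big).
$$
If $H\le2k$, take $t=k^{-2}$. If $H>2k$, then $Q<-H/(2k)$, and we take
$t=H/(2k)$. In both cases
$$
{\rm Prob}\big(|\tilde Q_+-Q_+|>k^{-2}\big)
\le2\exp\Big(-\frac{2^{k/8}}{16k^5}\Big)\le8^{-k}.
$$
So $|\Gamma^{j,a}(y)-\Gamma(y)|>k^{-2}$ for a proportion at most
$8^{-k}+\zeta(y)$ of the places $j\notin B$. Both functions vanish where $H=0$,
and in particular outside an interval of length $O(2^N)$. By (\ref{iid}) and
(\ref{shift}),
$$|\Gamma-A\Gamma|\le2k^{-2}+R_1,\qquad\|R_1\|_1=O(8^{-k})+o(1).$$
The places $j\in B$ have been absorbed in the term $o(1)$.

Choose $n=O(k)$ with $(1-c_0)^n\le2^{-k}$, and write
$$
\Gamma-S\Gamma=(1-S)\sum_{i=0}^{n-1}A^i(\Gamma-A\Gamma)+A^n(\Gamma-S\Gamma).
$$
The first term is at most $O(1/k)+R_2$ in modulus, where $R_2\ge0$ and
$\|R_2\|_1=O(k8^{-k})+o(1)$. Since $|\Gamma-S\Gamma|\le1$, we can take
$$R=\min\{1,R_2\}+|A^n(\Gamma-S\Gamma)|.$$
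The bound for $\|R\|_2$ follows from $\|\min\{1,R_2\}\|_2^2\le\|R_2\|_1$ and
Lemma \ref{gap}(ii).
\epf

\begin{Lemma}\label{stein}
The functions
$x\mapsto(\partial_s\Phi_s)(2^Nx)+\bar\varphi\rho(x)\Phi_s(2^Nx)$ are bounded in
$L^2(\R)$, uniformly in $s$, and for each $s$ they tend weakly to $0$.
\end{Lemma}

\pf Boundedness follows from $|\partial_s\Phi_s|\le Z$. So it suffices to test
against a Lipschitz function $w$ with compact support. Put
$w_N(y)=w(2^{-N}y)$. Let $W_0$ be the set of words that vanish on $B$, and put
$Y=2^k\sum_{f\in W_0}\varphi_f$. Then $Z=\av_uY(\cdot-\ell(u))$. As all these
terms are nonnegative,
\begin{equation}\label{palm}
\|Y\|_1=\bar\varphi,\qquad\|Y\|_2^2\le2^k\|Z\|_2^2,\qquad
\langle YH\rangle\le\|Z\|_2^2 .
\end{equation}

Differentiate the product $\Phi_s$. Write the differentiated word as $f+u$ with
$f\in W_0$, and translate the variable by $\ell(u)$. This yields
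$$
-\langle w_N\partial_s\Phi_s\rangle=\sum_u\sum_{f\in W_0}
\Big\langle w_N(\cdot+\ell(u))\,\varphi_f
\prod_{\substack{p\ne f\\ p+u\in W}}(1-s\varphi_p)\Big\rangle .
$$
If $p\neq f$ is heavy, then the words $p+u$ and $f+u$ differ in fewer than $k/8$
places of $B$. By ($**$), omitting the heavy factors costs $O(1/k)+o(1)$.
Replacing $w_N(\cdot+\ell(u))$ with $w_N$ costs $o(1)$. What remains is
$\langle w_NY(1-G)\rangle$. By Lemma \ref{constant} and (\ref{palm}),
$$
\langle Y|G-S\Gamma|\rangle\le\frac{\langle YH\rangle}k+O(1/k)+\|Y\|_2\|R\|_2
=O(1/k)+o(1).
$$
The function $w_N(1-S\Gamma)$ has Lipschitz constant $O(1/\Lambda)$, so it
changes by $o(1)$ under translation by $\ell(u)$. Hence we may also replace $Y$
with $Z$, and obtain
\begin{equation}\label{almost}
-\langle w_N\partial_s\Phi_s\rangle
=\langle w_NZ(1-S\Gamma)\rangle+O(1/k)+o(1).
\end{equation}

Next,
$$
\Big\|1-\Gamma-\av_u\Phi_s(\cdot+\ell(u))\Big\|_1
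\le\frac{\|H\|_1}k+\sum_{p\ {\rm heavy}}\mu_p\|\varphi_p\|_1
\le\frac{\bar\varphi}k+\bar\varphi\,2^{-k}\sum_{i<k/8}\binom ki .
$$
Applying $S$ and using $\ell(u)=o(\Lambda)$, we get
$\|1-S\Gamma-S\Phi_s\|_1=O(1/k)+o(1)$. This function is at most $1$ in modulus.
By the Cauchy--Schwarz inequality, we can replace $1-S\Gamma$ with $S\Phi_s$ in
(\ref{almost}) at the cost of $O(k^{-1/2})+o(1)$. The main terms then no longer
depend on $k$, so
$$-\langle w_N\partial_s\Phi_s\rangle=\langle w_NZ\,S\Phi_s\rangle+o(1).$$
Since $w_NS\Phi_s$ has Lipschitz constant $O(1/\Lambda)$, we may replace $Z$
with $S_{\Lambda/N}Z$, and then, by (\ref{macro}), with $\bar\varphi\rho_N$.
Finally, $S$ is symmetric and $\|S(w_N\rho_N)-w_N\rho_N\|_1\to0$. So the right
side equals $\bar\varphi\langle w_N\rho_N\Phi_s\rangle+o(1)$.
\epf

For $x\in\R$, let $\Xi_N(x)$ be the configuration of the $2^N$ points
$2^N(x_i-x)$, counted with multiplicity. Configurations carry the vague
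topology.

\begin{Theorem}\label{main}
For almost every $\beta\in(\beta_*,2)$ the following holds. Let $X$ be any
random variable with an absolutely continuous law. Then $\Xi_N(X)$ converges in
distribution to a point process which, given $X$, is a Poisson process on $\R$
with constant intensity $\rho(X)$.
\end{Theorem}

\pf Let $w$ be bounded and measurable with compact support. Since $\Phi_0=1$,
\begin{align*}
&\int w(x)\Big(\Phi_1(2^Nx)-e^{-\bar\varphi\rho(x)}\Big)dx\\
&\qquad=\int_0^1\!\!\int w(x)e^{-(1-s)\bar\varphi\rho(x)}
\Big((\partial_s\Phi_s)(2^Nx)+\bar\varphi\rho(x)\Phi_s(2^Nx)\Big)dx\,ds .
\end{align*}
By Lemma \ref{stein} and bounded convergence, this tends to $0$. As
$0\le\Phi_1\le1$, the left side tends to $0$ for every $w\in L^1(\R)$, and in
particular for the density of $X$.

Let $h\ge0$ be Lipschitz with compact support, and take $\varphi=1-e^{-th}$. For
all small $t\ge0$, we find that the Laplace transform of
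$\sum_{y\in\Xi_N(X)}h(y)$ at $t$ tends to the corresponding transform for the
stated limit. Convergence of Laplace transforms on an interval $[0,t_0]$
implies convergence in distribution. Since $h$ is arbitrary, the point
processes converge.
\epf

\begin{Theorem}\label{gaps}
For almost every $\beta\in(\beta_*,2)$, all $m\ge1$ and all
$t,t_1,\ldots,t_m\ge0$, we have, as $N\to\infty$,
\begin{itemize}
\item[(i)] $2^{-N}\#\{i:2^N(x_{i+1}-x_i)>t\}\to\int\rho(x)e^{-t\rho(x)}dx$,
\item[(ii)] $2^{-N}\#\{i:2^N\delta_\beta([x_{i+n-1},x_{i+n}])>t_n
\mbox{ for }1\le n\le m\}\to e^{-(t_1+\cdots+t_m)}$,
\item[(iii)] $2^{-N}\#\{(i,i'):i\ne i',\ 2^N|x_i-x_{i'}|\le t\}\to
2t\int\rho(x)^2dx$.
\end{itemize}
\end{Theorem}

\pf Let $w\ge0$ and $h$ be continuous functions with compact support on $\R$ and
$[0,\infty)^m$ respectively. For a configuration $\Xi$, let $F(\Xi)$ be the sum,
over its points in $[0,1]$ that have $m$ successors, of $h$ evaluated at the
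next $m$ gaps. The functional $F$ is almost surely continuous at a Poisson
process. By Lemma \ref{UI}, the functions $F(\Xi_N(x))$ are uniformly
integrable. Write $g_i=2^N(x_{i+1}-x_i)$, and let $E_1,\ldots,E_m$ be independent
exponential variables with mean $1$. Theorem \ref{main} gives
\begin{align*}
2^{-N}\sum_iw(x_i)h(g_i,\ldots,g_{i+m-1})&=\int w(x)F(\Xi_N(x))\,dx+o(1)\\
&\to\int w(x)\rho(x)\,
\mathbb E\,h\Big(\frac{E_1}{\rho(x)},\ldots,\frac{E_m}{\rho(x)}\Big)dx .
\end{align*}
Thus the empirical law of $(x_i,g_i,\ldots,g_{i+m-1})$ tends to the law of
$(X,E_1/\rho(X),\ldots,E_m/\rho(X))$, where $X$ has law $\delta_\beta$ and is
independent of the $E_n$. This proves (i).

For (ii), choose a continuous $\tilde\rho\ge0$ with compact support and
$\int|\rho-\tilde\rho|<\varepsilon$. The mean over $i$ of
$|2^N\delta_\beta([x_i,x_{i+1}])-\tilde\rho(x_i)g_i|$ is at most
$\varepsilon+o(1)$, and the mean of $|\tilde\rho(X)E_n/\rho(X)-E_n|$ is at most
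$\varepsilon$. Let $\varepsilon\to0$.

For (iii), let $F(\Xi)$ count the ordered pairs of different points at distance
at most $t$ whose first member lies in $[0,1]$. The left side of (iii) is
$\int F(\Xi_N(x))\,dx$. The integrands vanish outside a fixed bounded interval
and are uniformly integrable by Lemma \ref{UI}. For a Poisson process with
intensity $\rho(x)$, the mean of $F$ is $2t\rho(x)^2$.
\epf

\noindent
{\bf Remark 1.} Exceptional bases do exist. If $\beta$ is a root of a nonzero
polynomial with coefficients in $\{-1,0,1\}$, then most of the gaps are zero.
If $\beta$ is a Garsia number, then all gaps exceed a constant multiple of
$2^{-N}$, although $\delta_\beta$ has a bounded density [G]. So the Poisson law
does not follow from regularity of $\delta_\beta$ alone.

\section{Open problems and final remarks}

1. Theorem \ref{main} answers the question about $K_\beta$ raised in Section 1.
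A word $a$ begins an expansion of $x$ if and only if $\beta^N(x-x(a))\in
J_\beta$. Let $X$ be uniform on $J_\beta$. By (\ref{remainder}), for almost every
$\beta\in(\beta_*,2)$ the set
$$
\big\{(2/\beta)^N\pi_2\big(K_\beta^N(\omega,X)\big):\
\omega\in\{0,1\}^{\N}\big\}
$$
converges in distribution to a Poisson process on $[0,\infty)$ with the random
intensity $\rho(X)$. In particular, the smallest remainder at time $N$ exceeds
$t(\beta/2)^N$ with limiting probability
$(\beta-1)\int_{J_\beta}e^{-t\rho(x)}dx$.
\vskip .3cm

2. For $\Psi:\N\to[0,\infty)$, let $\mathcal W(\Psi)$ be the set of
$x\in J_\beta$ such that, for infinitely many $n$, some $a\in\{0,1\}^n$ satisfies
$$0\le x-x(a)\le\Psi(n).$$
This is a null set if $\sum2^n\Psi(n)<\infty$. Baker [B1] proved that for Garsia
numbers it has full measure whenever the series diverges, and conjectured the
same for almost every $\beta\in(1,2)$. For almost every $\beta$ in the interval
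of transversality, he obtained full measure for restricted classes of functions
$\Psi$ [B2], [B3]. Theorem \ref{gaps} removes all restrictions, because it
supplies well separated points at every large level. The deduction follows
Baker's method.

\begin{Theorem}\label{khintchine}
For almost every $\beta\in(\beta_*,2)$, the set $\mathcal W(\Psi)$ has full
measure in $J_\beta$ for every $\Psi$ with $\sum_n2^n\Psi(n)=\infty$.
\end{Theorem}

\pf By Theorem \ref{gaps}(i), there is a $c\in(0,1)$ such that for every large
$n$ we can select at least $2^{n-1}$ of the sums of length $n$, at mutual
distances greater than $c2^{-n}$. Put $\psi_n=\min\{2^n\Psi(n),c\}$, so that
$\sum\psi_n=\infty$. Let $T_n\subset J_\beta$ be the union of the intervals
$[x,x+2^{-n}\psi_n]$ over the selected sums $x$. Then
$\psi_n/2\le|T_n|\le\psi_n$. For $n<m$, each interval of $T_n$ meets at most
$2^{m-n}\psi_n/c+2$ intervals of $T_m$. Hence
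$$|T_n\cap T_m|\le\psi_n\psi_m/c+2^{n-m+1}\psi_m .$$
By the Kochen--Stone inequality [KS],
$$
|\mathcal W(\Psi)|\ge\limsup_{M\to\infty}
\frac{\big(\sum_{n\le M}|T_n|\big)^2}{\sum_{n,m\le M}|T_n\cap T_m|}\ge\frac c4 .
$$
This bound does not depend on $\Psi$, so it also holds for
$\Psi_k(n)=\beta^k\Psi(n+k)$. For every word $a$ of length $k$, the set
$\mathcal W(\Psi)$ contains $x(a)+\beta^{-k}\mathcal W(\Psi_k)$. It therefore
fills a fixed proportion of the interval $x(a)+\beta^{-k}J_\beta$. For each $k$
these intervals cover $J_\beta$, and Lebesgue's Density Theorem completes the
proof.
\epf

3. We have not been able to treat $1<\beta<\beta_*$. Sections 3--5 apply to any
$\beta\in(1,2)$ for which the conclusions of Theorem \ref{solomyak}, Lemma
\ref{EK} and Proposition \ref{good} hold. So the conjectures of [BS] and [B1]
would follow in full if the last two could be proved for almost every
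$\beta\in(1,2)$. Our proof of Lemma \ref{EK} needs only $\beta>\sqrt2$. For
Proposition \ref{good}, the obstacle is the set of polynomials with
coefficients in $\{-1,0,1\}$ that almost have a double zero.
\vskip .3cm

4. We know of no explicit base for which the conclusion of Theorem \ref{main}
holds. The base $\beta=3/2$ is a natural candidate.

\end{document}
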